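\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}
\title{Groves, Pfaffians and the arctic circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the model of random groves, the spanning forests counted by the cube equation. Groves form a Pfaffian process for arbitrary positive initial data. For critical weights on an arbitrary stepped surface we compute its kernel as a double contour integral. For uniform groves on a large triangle we deduce the local statistics at every point inside the arctic circle, an explicit limit shape for the trees, and the convergence of the frozen boundary to the Airy process.
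\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The cube equation, or discrete BKP equation \cite{Miwa}, is the recursion
\begin{equation}\label{cube}
t_x\,t_{x+\be_1+\be_2+\be_3}=t_{x+\be_1}t_{x+\be_2+\be_3}+t_{x+\be_2}t_{x+\be_1+\be_3}+t_{x+\be_3}t_{x+\be_1+\be_2}\qquad(x\in\Z^3).
\end{equation}
Deleting its last term gives the octahedron equation, or $T$-system, whose solutions are dimer partition functions \cite{Spe,DF}. Dimers form a determinantal process, and their behavior on the Aztec diamond is known in detail: the limit shape \cite{CEP}, the local statistics \cite{CJY}, and the Airy fluctuations of the arctic circle \cite{Joh}. In the conclusion of \cite{DF}, Di Francesco asks for an extension of his analysis of the $T$-system to the cube equation.

Carroll and Speyer \cite{CS} showed that the solution of \eqref{cube} counts spanning forests with a prescribed boundary connectivity, called groves. Petersen and Speyer \cite{PS} proved that a large uniform grove on a triangle is frozen outside the inscribed circle. The asymptotic probability of a single edge was studied in \cite{BP}, and arctic curves for other weights in \cite{Geo}. These three works rest on a generating function for one-edge probabilities. Kenyon and Wilson \cite{KW} expressed the partition function of groves as a Pfaffian. Kenyon \cite{K19} constructed translation invariant determinantal measures on spanning forests, and a variational theory of limit shapes in terms of measured foliations. To our knowledge, the joint law of the edges of a grove, its local limits and its fluctuations have remained unknown. A basic difficulty is that the trees run between three sides and cannot be oriented coherently, so that Temperley's bijection does not turn the model into a planar dimer model.

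In this paper we compute this joint law and its asymptotics. The central result is Theorem \ref{kernel}, which writes the correlations of the edges as Pfaffians of one explicit double contour integral, the same for every stepped surface of initial data. For uniform groves on the triangle of side $n\to\infty$ it has the following consequences.
\begin{itemize}
\item Near every point inside the arctic circle, the grove converges to an explicit determinantal process (Theorem \ref{bulk}).
\item The trees follow the level lines of an explicit function, with a three-pronged singularity at the center (Theorem \ref{shape}).
\item The frozen boundary fluctuates on the scale $n^{1/3}$ and converges to the Airy$_2$ process, away from the six points of the circle on the axes of symmetry (Theorem \ref{airy}).
\end{itemize}

Several of our tools are borrowed. The Pfaffian structure is the formula of \cite{KW}, recast with the fermions of \cite{CJSSS}. The Green functions are variants of Kenyon's local formula \cite{K02}. We count trees with flat $SL_2$ connections as in \cite{K11,KW15}, and we use the saddle point method of \cite{OR}. Double integrals of a similar form invert Kasteleyn matrices in \cite{BdT,BBG}.

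The plan is the following. Section 2 defines groves and derives their Pfaffian structure, and Section 3 computes the kernel. Sections 4, 5 and 6 treat the local statistics, the limit shape and the arctic circle. Section 7 lists what remains open.

\section{Cube equation and groves: arbitrary initial data}

\subsection{Definitions and initial data}

Put $a_j=e^{2\pi ij/3}$ for $j=1,2,3$. A point $x\in\R^3$ has {\it level} $x_1+x_2+x_3$ and {\it projection} $p(x)=\sum_jx_ja_j$.

Remove from the octant $\R^3_{\geq0}$ the cubes $x+[0,1]^3$, for $x$ in a finite order ideal of $\Z^3_{\geq0}$. The boundary $\cI$ of the remaining solid is a {\it stepped surface}. It is made of unit squares, the {\it faces}, which project to a rhombus tiling of the plane. Far from the origin it coincides with the three {\it walls} $x_\alpha=0$. Call a vector {\it admissible} if its coordinates are neither all positive nor all negative. The difference of two points of $\cI$ is admissible.

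A vertex of $\cI$ is odd or even according to its level. Each face has an odd diagonal, which joins two odd vertices, and an even diagonal. In projection one of them is {\it short} (length $1$) and the other is {\it long} (length $\sqrt3$).

Fix an odd $m\geq3$ such that the removed cubes lie strictly below level $m$. The vertices of level $m$ off the coordinate axes are the {\it nodes}, and a node on the wall $\alpha$ has {\it color} $\alpha$. Let $\cG$ be the graph whose vertices are the nodes and the odd vertices of level $<m$, and whose edges are the odd diagonals with an endpoint of level $<m$. It projects into a triangle with $m-1$ nodes on each side. If $\{\alpha,\beta,\gamma\}=\{1,2,3\}$, a node $x$ of color $\alpha$ has the single neighbor $x-\be_\beta-\be_\gamma$.

\begin{defn}
A {\it grove} is a spanning forest of $\cG$ in which every tree contains exactly two nodes, of different colors. The path joining them is the {\it trunk} of the tree. Given conductances $c_e>0$, a set of edges has weight $\prod c_e$. We write $Z$ for the total weight of the groves, and choose a grove with probability proportional to its weight.
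\end{defn}

By planarity all groves pair the nodes in the same way, in three nested families around the corners. Increasing $m$ only adds forced short diagonals. We complete a grove by the even diagonals of those faces whose odd diagonal it does not use. Up to $x\mapsto-x$, these are the groves of \cite{CS}.

The theorem of Carroll and Speyer expresses $t_0$, for initial data given on $\cI$, as the sum over groves of $\prod_{x\in\cI}t_x^{\deg x-2}$. This is a monomial times $Z$, where a diagonal $e=xx'$ crossing $ff'$ has $c_e=t_xt_{x'}/(t_ft_{f'})$. The solution $t_x=3^{(x_1+x_2+x_3)^2/4}$ of \eqref{cube} gives the {\it critical} conductances
\begin{equation}\label{critical}
c_e=\sqrt3\quad(e\text{ short}),\qquad c_e=1/\sqrt3\quad(e\text{ long}).
\end{equation}

The {\it flat} surface $\cI_n$ is obtained by removing the cubes with $x_1+x_2+x_3\leq n-2$. For it we take $m\in\{n+2,n+3\}$. Its vertices of level $n$, with the long diagonals between them, form a triangle $\cT_n$ of side $n$ in the triangular lattice. Restriction to $\cT_n$ identifies groves with the spanning forests of $\cT_n$ whose trees meet the boundary in the sets
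$$\{(0,k,n-k),(k,0,n-k)\}\qquad(0\leq k<n/2),$$
their images under cyclic permutations of the coordinates and, for even $n$, the set of the three midpoints of the sides \cite{CS,PS}. There are $3^{\lfloor n^2/4\rfloor}$ of them. They all have the same number of long diagonals, so \eqref{critical} gives the uniform measure.

\subsection{Pfaffian solution}\label{fermions}

To each vertex $x$ of $\cG$ attach anticommuting variables $\theta_x^1,\theta_x^2$, and set $\theta^3_x=-\theta^1_x-\theta^2_x$. Then $\theta_x^\alpha\theta_x^\beta=\epsilon^{\alpha\beta}\theta^1_x\theta^2_x$, where $\epsilon$ is antisymmetric and $\epsilon^{12}=\epsilon^{23}=\epsilon^{31}=1$. The Berezin integral $\int$ extracts the coefficient of $\prod_x\theta^1_x\theta^2_x$. For an oriented diagonal $e$, let $d_e$ denote the difference of a function along $e$. Let $\Delta F(x)=\sum_{x'\sim x}c_{xx'}(F(x)-F(x'))$, and put
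$$\eta_e=d_e\theta^1\,d_e\theta^2,\qquad S=\sum_ec_e\eta_e=\sum_x(\Delta\theta^1)_x\,\theta^2_x .$$
Set $\phi^\alpha=(-1)^{\alpha-1}\theta^\alpha$, so that $\phi^\alpha\phi^\beta=-\theta^1\theta^2$ whenever $\alpha<\beta$. List the nodes along the boundary with the colors in the order $1,2,3$. Let $\Theta$ be the product in this order of the $\phi_x^\alpha$, where $\alpha$ is the color of the node $x$. Define
$$\langle X\rangle=\int\Theta Xe^S\Big/\int\Theta e^S,\qquad G^{\alpha\beta}(x,y)=\langle\theta^\alpha_x\theta^\beta_y\rangle .$$

\begin{thm}\label{pfaffian}
For arbitrary positive conductances $\int\Theta e^S=\pm Z$, and for distinct edges $e_1,\dots,e_k$ of $\cG$
\begin{equation}\label{pf}
\PP(e_1,\dots,e_k\text{ are in the grove})=c_{e_1}\cdots c_{e_k}\Pf\big(d_{e_j}d_{e_l}G^{\alpha\beta}\big)_{(j,\alpha),(l,\beta)} .
\end{equation}
Here $\alpha,\beta\in\{1,2\}$, the indices are ordered lexicographically, and the two differences act on the two arguments of $G$. For fixed $y$ and $\beta$, the functions $\Psi^\alpha(x)=G^{\alpha\beta}(x,y)$ are the unique solution of
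\begin{enumerate}
\item[(i)] $\Psi^1+\Psi^2+\Psi^3=0$;
\item[(ii)] $\Psi^\alpha(x)=0$ if $x$ is a node of color $\alpha$;
\item[(iii)] $\Delta\Psi^\alpha(x)=\epsilon^{\alpha\beta}\delta_{xy}$ if $x$ is not a node, or is a node of color $\alpha$.
\end{enumerate}
\end{thm}

\begin{proof}
Expand $e^S=\prod_e(1+c_e\eta_e)$. The product of the $\eta_e$ around a cycle vanishes. For $e=xx'$, multiplying by $\eta_e$ and integrating over $\theta_x$ substitutes $\theta_{x'}$ for $\theta_x$. So only forests contribute, and each tree contracts to a single vertex. The integral at that vertex vanishes unless the tree contains exactly two nodes, of different colors, and then it equals $-1$. A noncrossing pairing reorders $\Theta$ by an even permutation. Hence all groves contribute with the same sign, and $\int\Theta e^S=\pm Z$. Since $\eta_e^2=0$, the left side of \eqref{pf} is $\langle\prod_jc_{e_j}\eta_{e_j}\rangle$.

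The factor $\Theta$ sets one variable to zero at each node. What remains is a Gaussian Berezin integral with Pfaffian $\pm Z\neq0$, and \eqref{pf} is Wick's theorem.

Properties (i) and (ii) are clear. For (iii), choose $\gamma\neq\alpha$ and let $\partial$ be the derivative in $\theta^\gamma_x$ at fixed $\theta^\alpha_x$. Then $\partial\Theta=0$, $\partial S=-\epsilon^{\alpha\gamma}(\Delta\theta^\alpha)_x$ and $\partial\theta_y^\beta=\epsilon^{\alpha\gamma}\epsilon^{\alpha\beta}\delta_{xy}$. So (iii) is the identity $\int\partial(\Theta e^S\theta^\beta_y)=0$. Finally, the homogeneous system says that $\Psi$ lies in the kernel of the skew form of the Gaussian integral, and this form is nondegenerate.
\end{proof}

\section{The kernel for critical weights}

From now on the conductances are given by \eqref{critical}, on diagonals of either parity.

\subsection{Discrete exponentials and Green functions}

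For $x\in\Z^3$ let
$$E_x(u)=\prod_{j=1}^3\Big(\frac{u+a_j}{u-a_j}\Big)^{x_j}.$$
We have $E_x(-u)=1/E_x(u)$ and $E_x(\infty)=1$. Moreover $E_x(0)=\pm1$ and $E_x(1/\bar u)=\pm\overline{E_x(u)}$, with the sign $+$ for even $x$ and $-$ for odd $x$. We call $1/\bar u$ the {\it mirror image} of $u$.

Let $e=xx'$ be a diagonal and $z=x'-x$. Let $b,b'\in\{\pm a_j\}$ be the sides at $x$ of its rhombus, in counterclockwise order, and let $f,f'$ be the vertices to which they lead. Then
\begin{equation}\label{CR}
E_z=\frac{(u+b)(u+b')}{(u-b)(u-b')},\qquad ic_e=\frac{b'-b}{b'+b},\qquad E_{f'}-E_f=ic_e(E_{x'}-E_x).
\end{equation}
Summing the last identity around $x$ shows that $x\mapsto E_x(u)$ is harmonic on the odd vertices of $\cI$.

The points $\pm a_j$ occur on the unit circle in the order
$$a_3,\ -a_2,\ a_1,\ -a_3,\ a_2,\ -a_1,\qquad\text{at the angles }0^\circ,60^\circ,\dots,300^\circ .$$
If three signs $\sigma_j$ are not all equal, the points $\sigma_ja_j$ are consecutive. So for admissible $z$ the poles of $E_z$ span a closed arc $I_z$ of at most $120^\circ$. For $z$ even and admissible, and $0<|w|\leq1$ with $w^6\neq1$, define
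\begin{equation}\label{green}
g_w(z)=\frac1{2\pi}\Re\int_w^{b_0}E_z(u)\frac{du}u ,
\end{equation}
where $b_0$ is any point of the unit circle outside $I_z$, and the path runs in the punctured unit disc. The choices do not matter, since the residue at $0$ is real and the form is imaginary along the circle. When $w=o$ is on the circle, the path and its mirror image form a loop, and
\begin{equation}\label{greenres}
g_o(z)=\frac1{2i}\sum_b\Res_{u=b}\frac{E_z(u)}u ,
\end{equation}
summed over the poles on the counterclockwise arc from $o$ to $b_0$. In particular $g_o(z)=0$ if $o\notin I_z$. For $z$ as in \eqref{CR} we find
\begin{equation}\label{neighbor}
g_o(z)=-c_e^{-1}\,\one_{o\in I_z}.
\end{equation}

\begin{lemma}\label{common}
Consider unit lattice squares or cubes that consist of admissible vectors and share a point $z^0\neq0$. Then some point $b_0$ of the circle lies outside $I_z$ for all their vertices $z$.
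\end{lemma}

\begin{proof}
Each cell lies in a closed orthant whose signs $\sigma_j$ are not all equal. Indeed, if it lies in the positive or the negative orthant, then some coordinate vanishes on it and we may change that sign. Choose $j$ with $z^0_j\neq0$. The sign $\sigma_j$ is the same for all these orthants. The corresponding arcs of $120^\circ$ all contain $\sigma_ja_j$, so they avoid $b_0=-\sigma_ja_j$.
\end{proof}

\begin{lemma}\label{fundamental}
On the odd vertices of $\cI$ we have $\Delta_x\,g_o(x-y)=\delta_{xy}$.
\end{lemma}

\begin{proof}
If $x\neq y$, apply Lemma \ref{common} to the faces around $x$, translated by $-y$. We may use one path in \eqref{green} for $x$ and all its neighbors, and harmonicity follows from that of $E$. If $x=y$, the direction $o$ points into exactly one rhombus at $y$, and we use \eqref{neighbor} and $g_o(0)=0$.
\end{proof}

\subsection{Contour integral solution}

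For $\alpha\neq\beta$ let $o_{\alpha\beta}$ be the midpoint of the $60^\circ$ arc between $a_\alpha$ and $-a_\beta$. For instance $o_{12}=i$.

\begin{thm}\label{kernel}
On any stepped surface with critical conductances,
\begin{equation}\label{main}
G^{\alpha\beta}(x,y)=\epsilon^{\alpha\beta}g_{o_{\alpha\beta}}(x-y)+\frac i4\Res_{u=a_\alpha}\Res_{v=a_\beta}\frac{E_x(u)E_y(v)}{uv}\,\frac{u-v}{u+v},
\end{equation}
the first term being absent for $\alpha=\beta$. If \eqref{main} is used to define $G$ for pairs of even vertices, then \eqref{pf} also holds for any family of distinct even diagonals.
\end{thm}

\begin{proof}
We check (i)--(iii) for the right side of \eqref{main}.

(i) Let $v$ be close to $a_\beta$. Since $x$ is odd, the form $E_x(u)\frac{u-v}{u+v}\frac{du}u$ has residues $1$ at $0$, $-1$ at $\infty$, and $2/E_x(v)$ at $-v$. Its other poles are among the $a_\alpha$. So the sum over $\alpha$ of the second term of \eqref{main} is
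$$-\frac i2\Res_{v=a_\beta}\frac{E_{y-x}(v)}v=\frac1{2i}\Res_{u=-a_\beta}\frac{E_{x-y}(u)}u .$$
The two points $o_{\alpha\beta}$ lie on either side of $-a_\beta$, and $\epsilon^{\alpha\beta}=1$ for the counterclockwise one. By \eqref{greenres} the first terms add up to the opposite quantity.

(ii) Let $x$ be any odd vertex on the wall $\alpha$. Then $E_x$ has no pole at $a_\alpha$ and the double residue vanishes. Let $\{\alpha,\beta,\gamma\}=\{1,2,3\}$. As $a_\alpha$ is not a pole of $E_{x-y}$, the arc $I_{x-y}$ contains $o_{\alpha\beta}$ only if the poles are exactly $-a_\beta$ and $-a_\gamma$. Thus the right side of \eqref{main} vanishes unless
\begin{equation}\label{cone}
y_\alpha=0,\qquad y_\beta>x_\beta,\qquad y_\gamma>x_\gamma .
\end{equation}
If $x$ is a node, no vertex $y$ of $\cG$ satisfies this.

(iii) If $x$ is not a node, use Lemma \ref{fundamental} and the harmonicity of $E$. If $x$ is a node of color $\alpha$, its only neighbor $x'$ lies on the same wall at level $m-2$. Condition \eqref{cone} holds for $x'$ only when $y=x$. By \eqref{neighbor} we get $\Psi^\alpha(x')=-\epsilon^{\alpha\beta}\delta_{xy}/c_{xx'}$, as required.

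We turn to the last assertion. Fix distinct faces, and let $M$ be the matrix with entries $\sqrt{c_ec_{e'}}\,d_ed_{e'}G^{\alpha\beta}$ built on their odd diagonals. Let $M^*$ be the same matrix built on their even diagonals, oriented as in \eqref{CR}. By inclusion--exclusion, the probability that the grove contains all these even diagonals is $\Pf(J-M)$, where $J$ is block diagonal with blocks $(\epsilon^{\alpha\beta})_{\alpha,\beta\leq2}$. So it suffices to show $M^*=J-M$.

By \eqref{CR}, passing from the odd to the even diagonal of a face multiplies $\sqrt{c_e}\,d_eE$ by $i$. Hence the double residues in $M$ and $M^*$ are opposite. The difference set of two distinct faces is a box with sides $2,2,0$ or $2,1,1$. Its unit cells all contain its center, which is not $0$. By Lemma \ref{common} we may use one $b_0$ in \eqref{greenres} for all pairs of vertices of these faces. Since $E_{x-y}(u)=E_x(u)E_y(-u)$, the $g$-terms for distinct faces are opposite too.

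For a single face, \eqref{neighbor} gives $c_e\,d_ed_eg_o=\one_{o\in I_z\cup I_{-z}}$. The four arcs belonging to the two diagonals tile the circle, so the two values add up to $1$.
\end{proof}

\begin{example}
For the edge of $\cT_n$ joining $(0,1,n-1)$ to $(1,0,n-1)$, both poles in \eqref{main} are simple, and \eqref{pf} gives the probability $1-3^{1-n}$. This edge is indeed used by $2$ of the $3$ groves on $\cT_2$, and by $8$ of the $9$ groves on $\cT_3$.
\end{example}

\section{Uniform groves: local statistics}

\subsection{The local limit}

Points of the rescaled triangle are vectors $\xi\in\R^3_{\geq0}$ of level $1$. Write $p=p(\xi)$. The arctic circle is $|p|=1/2$. For $|p|\leq1/2$ define $w$, up to sign, by
\begin{equation}\label{defw}
w^2=\frac{-2\bar p}{1+\sqrt{1-4|p|^2}} .
\end{equation}

\begin{thm}\label{bulk}
Let $x^{(n)}\in\cT_n$ be such that $x^{(n)}/n\to\xi$, with $|p(\xi)|<1/2$. The uniform grove on $\cT_n$, translated by $-x^{(n)}$, converges locally in law to the determinantal process on the edges of the triangular lattice with kernel
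$$K_w(e,e')=\tfrac1{\sqrt3}\,d_ed_{e'}\,g_w(x-y).$$
\end{thm}

The differences remove the pole of the integrand of \eqref{green} at $0$, so $K_w$ extends continuously to $w=0$. Changing the sign of $w$ transposes it. Permutations of the coordinates act on $u$ and $w$ by rotations and reflections, compatibly with \eqref{green} and \eqref{defw}. We may therefore assume that $x^{(n)}$ and $\xi$ satisfy
\begin{equation}\label{sector}
\xi_1\leq\xi_2\leq\xi_3 .
\end{equation}
Moving $x^{(n)}$ by one step if necessary, we also assume $p(x^{(n)})\neq0$. Under \eqref{sector}, if $p\neq0$ then $\arg p\in[-60^\circ,0^\circ]$, and we choose $w$ with $\varphi=\arg w\in[90^\circ,120^\circ]$.

\subsection{Saddle points and contours}\label{contours}

Put
$$\Phi(u)=\sum_j\xi_j\log\frac{a_j+u}{a_j-u},\qquad U_j(u)=\log\Big|\frac{a_j+u}{a_j-u}\Big|,\qquad U=\Re\Phi=\sum_j\xi_jU_j ,$$
with $\Phi$ holomorphic in the unit disc and $\Phi(0)=0$. The function $U$ is odd and mirror symmetric. The function $U_j$ has the sign of $\Re(u\bar a_j)$. The sum $U_1+U_2+U_3=\log|(1+u^3)/(1-u^3)|$ vanishes on the rays at odd multiples of $30^\circ$. Consequently, under \eqref{sector},
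\begin{equation}\label{rays}
U=(\xi_3-\xi_2)U_3\geq0\ \text{ on the ray at }30^\circ,\qquad U=(\xi_2-\xi_1)U_2\geq0\ \text{ on the ray at }270^\circ .
\end{equation}
A direct computation gives
\begin{equation}\label{deriv}
\Phi'(u)=\frac{2(pu^4+u^2+\bar p)}{1-u^6},
\end{equation}
so the critical points are $\pm w$ and their mirror images. On the ray $u=re^{i\varphi}$ through $w$,
$$u\Phi'(u)=\frac{2\big(1-|p|(r^2+r^{-2})\big)}{u^{-3}-u^3}.$$
The numerator is negative for $r<|w|$ and positive for $|w|<r<1$. For $r<1$, the real and imaginary parts of $1/(u^{-3}-u^3)$ have the signs of $\cos3\varphi\geq0$ and $\sin3\varphi\leq0$. We conclude:
\begin{enumerate}
\item[(R1)] $U(w)\leq0$, and $U\geq U(w)$ on the ray through $w$. If $\xi_1<\xi_2$, then $U(w)<0$, and the minimum on the ray is attained only at $w$ and $1/\bar w$.
\item[(R2)] $\Im\Phi(w)>0$ if $\xi_2<\xi_3$, and $\Im\Phi(w)=0$ if $\xi_2=\xi_3$.
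\end{enumerate}

Suppose $0<|p|<1/2$. Let $B$ be the sector $30^\circ<\arg v<\varphi$. If $\varphi$ is close to $120^\circ$, indent it near $a_1$, where $U$ is large. Then $-a_2$ is the only sixth root of unity in $\overline B$, and $U\geq U(w)$ on $\partial B$.

The two directions of steepest descent at $w$ point to opposite sides of the ray through $w$. Each enters a component of $\{U<U(w)\}$ in the closed unit disc. By \eqref{rays} and (R1), these components lie in the sectors $(30^\circ,\varphi)$ and $(\varphi,270^\circ)$. Apply the minimum principle to each component together with its mirror image. It shows that the component contains a point where $U=-\infty$, which must be $-a_2$ for the first and $-a_3$ for the second.

Inside these components, join $w$ to points of the unit circle just after $-a_2$ and just before $-a_3$. The two arcs and their mirror images bound a region $A$ that contains $a_1$, and contains no other sixth root of unity, nor $0$ or $\infty$. On $\partial A$ we have $U<U(w)$ except at $w$ and $1/\bar w$. As $U$ is odd and $U(w)\leq0$, the curves $\partial A$ and $-\partial A$ are disjoint, and hence so are $\overline A$ and $-\overline A$. The curves $\partial A$ and $\partial B$ meet only at $w$ and $1/\bar w$, transversally. The arc $\partial A\cap B$ runs from $w$ to $1/\bar w$ and crosses the circle between $-a_2$ and $a_1$.

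We need these contours for $x^{(n)}/n$ in place of $\xi$, uniformly in $n$. Write $U_n,w_n,A_n,B_n$ for the corresponding objects. If $p(\xi)\neq0$, we obtain $A_n$ from $A$ by mirror symmetric diffeomorphisms that send $w$ to $w_n$ and tend smoothly to the identity.

If $p(\xi)=0$, then $w_n\to0$. By \eqref{deriv}, the increment of the action from $w_n$ to $w_n+h$ is
$$(2+o(1))\,w_nh^2+(\tfrac23+o(1))\,h^3+O(h^4).$$
Its real part is at most $-c|h|^3$ when $h$ is small and $\arg h\in\{45^\circ,195^\circ\}$. We start $\partial A_n$ with two segments of a small fixed length in these directions. We continue to the circle inside the sectors $(30^\circ,90^\circ)$ and $(150^\circ,210^\circ)$, where the limit of $U_n$ is negative, keeping the arguments in a closed subinterval of $(30^\circ,210^\circ)$.

In both cases the following hold, with respect to spherical arc length. The function $e^{n(U_n-U_n(w_n))}$ is at most $1$ on $\partial A_n$ and tends to $0$ away from $w$ and $1/\bar w$. The kernel $\frac{u-v}{u+v}$ is uniformly bounded on $\partial A_n\times\partial A_n$ and on $\partial B_n\times\partial B_n$. The kernel $\frac{u+v}{u-v}$ is uniformly integrable on $\partial A_n\times\partial B_n$.

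\begin{lemma}\label{asymp}
Let $e,e'$ be diagonals of $\cI_n$ of the same parity, at bounded distance from $x^{(n)}$. Then
$$d_ed_{e'}G^{11}=o\big(e^{2nU_n(w_n)}\big),\qquad d_ed_{e'}G^{22}=O\big(e^{-2nU_n(w_n)}\big),\qquad d_ed_{e'}\big(G^{12}-g_w(x-y)\big)\to0 .$$
If $\xi_1<\xi_2$, the same holds without the differences.
\end{lemma}

\begin{proof}
The forms $d_eE(\pm u)\,du/u$ are regular at $0$ and $\infty$. On our contours they are bounded by $Ce^{\pm nU_n(u)}$ times spherical length. Computing the residues at $a_1$ on $\partial A_n$, and those at $a_2$ on $-\partial B_n$, gives the first two estimates.

For the third, change $v$ into $-v$. For $u\in\partial A_n$, the integral in $v$ over $\partial B_n$ picks up the pole at $-a_2$, and also the pole $v=u$ when $u\in B_n$. Therefore, after applying $d_ed_{e'}$ to both sides,
$$G^{12}(x,y)=g_i(x-y)+\frac1{4\pi}\int_{\partial A_n\cap B_n}E_{x-y}(u)\frac{du}u+\frac{i}{4(2\pi i)^2}\oint_{\partial A_n}\oint_{\partial B_n}\frac{E_x(u)}{E_y(v)}\,\frac{u+v}{u-v}\,\frac{dv\,du}{uv}.$$
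The double integral tends to $0$. By mirror symmetry the middle term is $\frac1{2\pi}\Re\int_{w_n}^iE_{x-y}\,du/u$, so the first two terms add up to $g_{w_n}(x-y)$.

If $\xi_1<\xi_2$, then $U(w)<0=U(0)$. We may cut off the corners of $B_n$ at $0$ and $\infty$ along fixed circles, and the differences are no longer needed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bulk}]
By Theorem \ref{kernel}, formula \eqref{pf} applies to the edges of $\cT_n$ for either parity of $n$. Multiply the rows and columns with $\alpha=1$ by $e^{-nU_n(w_n)}$, and those with $\alpha=2$ by the inverse factor. The Pfaffian is unchanged. Its $11$ entries now tend to $0$ and the others stay bounded, so it tends to the determinant of the limiting $12$ block.
\end{proof}

\begin{example}
By \eqref{CR} we have $c_e(2-E_z-E_{-z})\,du/u=2i\,d\log\frac{u^2-b'^2}{u^2-b^2}$. So the limiting probability of an edge parallel to $\be_j-\be_k$ is the harmonic measure, seen from $w^2$, of the $120^\circ$ arc between $a_j^2$ and $a_k^2$. This one-edge limit is the quantity studied in \cite{BP}.
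\end{example}

\section{Uniform groves: the limit shape}

\subsection{Height functions}

For $x\in\cT_n$, let $y$ be a boundary vertex of $\cT_n$ in the tree of $x$, and put $h_\gamma(x)=\max(0,y_\gamma-n/2)$. These three numbers do not depend on $y$. At most one of them is nonzero, and together they identify the tree of $x$.

Define $H_\gamma(\xi)=0$ unless $\xi_\gamma$ is the largest coordinate of $\xi$. In that case put
$$H_\gamma(\xi)=\begin{cases}\displaystyle\frac1\pi\Big|\sum_{j=1}^3\xi_j\arg\frac{a_j+w}{a_j-w}\Big|&\text{if }|p(\xi)|<1/2,\\[10pt] \xi_\gamma-1/2&\text{otherwise,}\end{cases}$$
with $w$ as in \eqref{defw} and the arguments in $(-\pi/2,\pi/2)$.

\begin{thm}\label{shape}
For the uniform grove on $\cT_n$ and $\gamma=1,2,3$,
$$\max_{x\in\cT_n}\big|h_\gamma(x)/n-H_\gamma(x/n)\big|\to0\qquad\text{in probability.}$$
\end{thm}

By (R2), the three functions $H_\gamma$ vanish together exactly on the three segments from the center to the midpoints of the sides.

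For an even vertex $f$, let $N_\gamma(f)$ be the number of trunks that have no end of color $\gamma$ and separate $f$ from the nodes of color $\gamma$. It differs by a bounded amount from $h_\gamma$ at the nearby vertices of $\cT_n$. Orient the trunks with an end of color $1$ away from that end. Then $X(f)=N_3(f)-N_2(f)$ is, up to a constant, the number of these trunks that have $f$ on their right.

\subsection{Connections}

Take a path of even diagonals and a matrix $T\in SL_2$ acting on $(\theta^1,\theta^2)$. For each edge $e=xx'$ of $\cG$ crossed by the path, with $x$ on the left, replace $\eta_e$ by
$$(\theta_x-T\theta_{x'})^1\,(\theta_x-T\theta_{x'})^2 .$$
Let $Z_T$ be the resulting integral $\int\Theta e^S$, with its sign normalized so that $Z_{\rm Id}=Z$.

Expand $Z_T$ as in Section \ref{fermions}. Contracting such an edge now substitutes $T\theta_{x'}$ for $\theta_x$. By counting degrees, each component of a contributing subgraph is of one of two kinds.
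\begin{itemize}
\item A tree with two nodes, of colors $\alpha\leq\beta$. It contributes $-\int(T^k\phi)^\alpha\phi^\beta$. Here $k$ is the net number of times that its trunk, oriented from the earlier node to the later one, crosses the path from left to right.
\item A component with one cycle and no node. It contributes $\det(1-T^k)=2-\operatorname{tr}T^k$, where $k$ is the net crossing number of the cycle.
\end{itemize}

A diagonal $T$ counts trunks, but it also gives weight to forests with trunks joining two nodes of color $3$. We first control these with a unipotent $T$, for which all contributions are nonnegative.

Fix $\xi$ inside the arctic circle with $\xi_1<\xi_2<\xi_3$, and even vertices $f,f'$ equal to $n\xi+o(n)$. Consider spanning forests with exactly two nodes in each tree. Call a trunk {\it stray} if it has no end of color $1$, and separates $f$ or $f'$ from the nodes of color $1$. Call a forest {\it exceptional} if it has a stray trunk, and all its trunks with both ends of the same color are stray.

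\begin{lemma}\label{stray}
The total weight of the exceptional forests is at most $Ce^{-cn}Z$.
\end{lemma}

\begin{proof}
Join $f$ and $f'$ to the middle of the side of color $1$ by two paths of length $O(n)$, along which $x_2-x_1\geq\delta n$ and $x_3-x_1\geq\delta n$ for some $\delta>0$. On both paths use the matrix $T$ given by
$$(T\phi)^1=\phi^1,\qquad (T\phi)^\alpha=\phi^\alpha+s\phi^1\quad(\alpha=2,3),$$
composing the matrices on edges that are crossed twice. Cycles contribute $0$. Trees with a node of color $1$ contribute as before. The other trees contribute $\one_{\alpha<\beta}+ks$.

The trunks of these last trees all have the nodes of color $1$ on the same side. So for a suitable $s=\pm1$, the number $ks$ counts how many of the points $f,f'$ the trunk separates from those nodes. Hence the weight of the exceptional forests is at most $Z_T-Z$.

On the other hand $T$ changes $\eta_e$ by $\pm\theta_x^1\theta^1_{x'}$, so that
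$$Z_T/Z=\Big\langle\exp\sum\pm c_e\,\theta^1_x\theta^1_{x'}\Big\rangle ,$$
with $O(n)$ terms in the sum. Suppose $|G^{11}|\leq\varepsilon$ on the vertices involved. By Wick's theorem the term of order $j$ is at most $(Cn\varepsilon)^j(2j-1)!!/j!\leq(2Cn\varepsilon)^j$. It remains to see that $\varepsilon$ is exponentially small.

Compute both residues of $G^{11}$ on the boundary of $\{90^\circ\leq\arg u\leq150^\circ,\ r\leq|u|\leq1/r\}$, and write
$$\log|E_x|=x_1(U_1+U_2+U_3)+(x_2-x_1)U_2+(x_3-x_1)U_3 .$$
On this contour $U_2\leq0$, $U_3\leq0$ and $U_2+U_3\leq-cr$, while $U_1+U_2+U_3=O(r^3)$. For a small fixed $r$ we get $\log|E_x|\leq-c'n$, and the lemma follows.
\end{proof}

Let $H(\xi)=\Im\Phi(w)/\pi$. Since $\Phi'(w)=0$, its derivative along a vector $d$ of level $0$ is $\partial_dH=\frac1\pi\sum_jd_j\vartheta_j$, where $\vartheta_j=\arg\frac{a_j+w}{a_j-w}$.

\begin{lemma}\label{increment}
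Let $d=\be_j-\be_l$ with $j\neq l$, and let $\xi$ and $f$ be as above. Then
$$\lim_{R\to\infty}\limsup_{n\to\infty}\EE\Big|\frac{X(f+Rd)-X(f)}R-\partial_dH(\xi)\Big|=0 .$$
\end{lemma}

\begin{proof}
Join $f$ to $f'=f+Rd$ by $R$ translates of a shortest path of even diagonals from $f$ to $f+d$. Use $T=\operatorname{diag}(e^s,e^{-s})$. We compute the first two derivatives of $F(s)=Z_T/Z$ at $s=0$ in two ways. Below, $o(1)$ refers to $n\to\infty$ at fixed $R$.

A trunk with two ends of color $1$, or two of color $2$, contributes $0$. One with two ends of color $3$ contributes $\pm2\sinh ks$, which vanishes unless the trunk is stray. A grove without stray trunks contributes $e^{sV}$, where $V=X(f)-X(f')$. A cycle contributes $2-2\cosh ks$, with $|k|\leq1$. By Lemma \ref{stray},
$$F'(0)=\EE V+o(1),\qquad F''(0)=\EE V^2-2W+o(1).$$
Here $WZ$ is the weight of the configurations with exactly one cycle, which separates $f$ from $f'$, and in which each trunk joins two different colors.

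Such a cycle contains an edge $xx'$ crossed by the path. Deleting that edge leaves a tree without nodes that contains $x$, and forests of this kind have total weight $Z\langle\theta^1_x\theta^2_x\rangle$. Thus $W\leq\sum c_eG^{12}(x,x)=O(R)$, by Lemma \ref{asymp}.

Now put $J_\pm=\sum c_e(\theta^1_x\theta^2_{x'}\pm\theta^1_{x'}\theta^2_x)$, summed over the crossed edges. Differentiating under the integral gives
$$F'(0)=\langle J_-\rangle,\qquad F''(0)=\langle J_-^2\rangle-\langle J_+\rangle,\qquad\text{where }\langle J_+\rangle=O(R).$$
For one step $\delta$ of the path, crossing $e$ with $z=x'-x$, formula \eqref{CR} gives
$$c_e(E_{-z}-E_z)\frac{du}u=-2i\,d\log E_\delta .$$
Choose $b_0$ outside $I_z\cup I_{-z}$. At such a point $\sum_j\delta_j\arg\frac{a_j+b_0}{a_j-b_0}=0$. Hence $c_e(g_w(-z)-g_w(z))=-\frac1\pi\sum_j\delta_j\vartheta_j$. Summing over the path and using Lemma \ref{asymp}, we obtain $\EE V\to-R\,\partial_dH$.

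By Wick's theorem, $\langle J_-^2\rangle-\langle J_-\rangle^2$ is a sum, over pairs of crossed edges, of products $G^{11}G^{22}$ and $G^{12}G^{12}$. The former tend to $0$. The latter tend to products $g_w(kd+z_0)\,g_w(-kd+z_1)$, where $z_0,z_1$ are bounded and the two edges are $k$ periods apart.

We claim that $g_w(kd+z_0)=o(|E_d(w)|^k)$ as $k\to+\infty$. By the minimum principle and mirror symmetry, $w$ can be joined to a zero $b_0$ of $E_d$ by a path in the punctured disc along which $|E_d|<|E_d(w)|$. For large $k$ the point $b_0$ is opposite to a pole of $E_{kd+z_0}$, so it may be used in \eqref{green}. The claim follows by dominated convergence.

The same holds for $-d$, so the products tend to $0$ as $|k|\to\infty$. Altogether $\limsup_n\operatorname{Var}V=o(R^2)$ as $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shape}]
Each $h_\gamma$ changes by at most $1$ along an edge of $\cT_n$. So the rescaled heights are tight for the uniform norm. Let $(\bar h_1,\bar h_2,\bar h_3)$ be a subsequential limit in law.

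Let $D$ be the part of the open disc where $\xi_1<\xi_2<\xi_3$. Sum the increments of Lemma \ref{increment} against a test function supported in $D$. Let $n\to\infty$ and then $R\to\infty$, using bounded convergence. This shows that $\bar h_3-\bar h_2-H$ is almost surely constant on $D$. At the boundary point $(0,\frac12,\frac12)$ the heights vanish, and $H$ tends to $0$ by (R2). So the constant is $0$.

Since $H>0$ on $D$ and at most one height is nonzero, we get $\bar h_\gamma=H_\gamma$ on $D$ for all $\gamma$. By symmetry and continuity this holds on the closed disc.

On the arc of the circle facing the corner $\xi_3=1$ we have $\vartheta_1=\vartheta_2=-\pi/2$ and $\vartheta_3=\pi/2$. So $\bar h_3=\xi_3-\frac12$ on this arc, and the same is true at the corner. By the Lipschitz bound, $\bar h_3-\xi_3$ is nonincreasing in the directions $\be_3-\be_1$ and $\be_3-\be_2$. Every point between the arc and the corner lies on a path from the arc to the corner whose directions are nonnegative combinations of these two. Hence $\bar h_3=\xi_3-\frac12$ in this region, and the other two heights vanish there. The other corners follow by symmetry.
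\end{proof}

\section{Uniform groves: the arctic circle}

\subsection{The Airy process}

Near the corner $\xi_3=1$ the trees are the straight rows $x_3=r$. Write $x^{r,k}=(k,n-r-k,r)$. Let $L_r$ be the largest $k$ such that the grove contains the whole path $x^{r,0},x^{r,1},\dots,x^{r,k}$. This is where the row $r$, followed from the side $x_1=0$, leaves the frozen region.

For $\frac12<\rho<\frac23$, the line $\xi_3=\rho$ first meets the arctic circle at $\xi_1=\ell(\rho)$, where
$$\ell(\rho)=\frac{1-\rho-\sqrt{\rho(2-3\rho)}}2 .$$
We also set
$$\kappa=\frac{(2\rho-1)^2}{8\,\rho^{1/2}(2-3\rho)^{3/2}},\qquad \nu=\frac{2\rho-1}{4\sqrt2\,\rho\,(2-3\rho)^{3/2}} .$$

\begin{thm}\label{airy}
Fix $\rho\in(\frac12,\frac23)$ and let $r(\tau)=\lfloor\rho n+\tau(\kappa n)^{2/3}/\nu\rfloor$. For the uniform grove on $\cT_n$, the process
$$\tau\mapsto\frac{n\,\ell(r(\tau)/n)-L_{r(\tau)}}{(\kappa n)^{1/3}}$$
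converges in finite-dimensional distributions to the Airy$_2$ process $\mathcal A(\tau)$. In particular its one-point law tends to the GUE Tracy--Widom distribution.
\end{thm}

We use the following description of $\mathcal A$ from \cite{PrS,Joh}; see \cite{BK} for the contour integral form. For $\tau_1<\dots<\tau_N$, the probability that $\mathcal A(\tau_j)-\tau_j^2\leq s_j$ for all $j$ is $\det(1-\mathcal K)$ on $\bigoplus_jL^2(s_j,\infty)$, where
\begin{equation}\label{airykernel}
\mathcal K(\tau,s;\tau',s')=-\one_{\tau>\tau'}\frac{e^{-\frac{(s-s')^2}{4(\tau-\tau')}}}{\sqrt{4\pi(\tau-\tau')}}+\frac1{(2\pi i)^2}\iint\frac{e^{u^3/3+\tau u^2-su}}{e^{v^3/3+\tau'v^2-s'v}}\,\frac{du\,dv}{u-v}.
\end{equation}
Here $u$ runs upwards with asymptotic directions $e^{\pm i\pi/3}$. The variable $v$ runs upwards, to the left of $u$, with asymptotic directions $e^{\pm2i\pi/3}$.

\subsection{Contours}

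Let $\xi=(\ell(\rho),1-\rho-\ell(\rho),\rho)$, and keep the notation $\Phi,U,w,\varphi$ of Section \ref{contours}. Now $|w|=1$ and $90^\circ<\varphi<120^\circ$. Put
$$\lambda=E_{\be_1-\be_2},\qquad\mu=E_{\be_3-\be_2},\qquad Y=i\sqrt3\,\frac{1+u^2}{1-u^2},\qquad q=\frac{2-3\rho}\rho\in(0,1).$$
We have $\Im Y>0$ in the unit disc. Direct computation gives
\begin{equation}\label{Yid}
\frac{(\lambda+1)^2}\lambda=\frac{16}{1-Y^2},\qquad
\frac{d\Phi}{d\log\lambda}=\frac\rho4\Big(Y+\frac qY-2\sqrt q\Big),\qquad
\frac{d\log\mu}{d\log\lambda}=\frac12+\frac14\Big(Y-\frac3Y\Big).
\end{equation}
Thus $Y(w)=\sqrt q$ and $\lambda(w)>(2+\sqrt3)^2$. In the local coordinate $\zeta=\log(\lambda/\lambda(w))$ we have $d\zeta/dY=4\sqrt q/((1-q)\sqrt{3+q})$ at $w$. Substituting in \eqref{Yid} gives
\begin{equation}\label{taylor}
\Phi-\Phi(w)=\frac\kappa3\zeta^3+O(\zeta^4),\qquad\log\frac\mu{\mu(w)}=-\ell'(\rho)\zeta+\nu\zeta^2+O(\zeta^3),\qquad\ell''(\rho)=\frac{2\nu^2}\kappa .
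\end{equation}

Let $\Omega$ be the component of $\{|\lambda|>\lambda(w)\}$ that contains $a_1$. The map $\lambda$ has degree two and critical points $\pm i$. On the real and imaginary axes $|\lambda|\leq(2+\sqrt3)^2$. Hence $\overline\Omega$ lies in the open second quadrant, and $1/\lambda$ maps it bijectively onto a disc.

\begin{lemma}\label{monotone}
Both $U$ and $|\mu|$ decrease strictly along each half of $\partial\Omega$, starting from $w$.
\end{lemma}

\begin{proof}
By mirror symmetry, consider the half inside the unit disc. There $d\log\lambda$ is a positive multiple of $i$. So we must show that the last two expressions in \eqref{Yid} have positive imaginary part. This is clear for the last one. For the other it amounts to $|Y|>\sqrt q$. The first identity in \eqref{Yid} implies
$$|\lambda|+\frac1{|\lambda|}=\frac{|\lambda+1|^2+|\lambda-1|^2}{2|\lambda|}=\frac{8+2|3+Y^2|}{|1-Y^2|}.$$
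If $Y$ is not real and $|Y|\leq\sqrt q$, this is strictly smaller than its value at $w$, which is impossible on $\partial\Omega$.
\end{proof}

Let $B$ be the sector $30^\circ<\arg v<\varphi$, with small neighborhoods of $0$ and $\infty$ removed. By \eqref{rays} and (R1), $U>U(w)$ on $\partial B\setminus\{w\}$. We also have $|\lambda|<\lambda(w)$ there. Indeed $\log|\lambda|=U_1-U_2$. On the ray through $w$ both $U_1$ and $-U_2$ are largest at $w$, and on the ray at $30^\circ$ we have $|\lambda|\leq2+\sqrt3$.

Near $w$ both $\partial\Omega$ and $\partial B$ are tangent to the imaginary $\zeta$-axis. For small $\zeta$ with $\pi/3\leq|\arg\zeta|\leq2\pi/3$, the function $U$ is decreasing in $\Re\zeta$, by \eqref{taylor}. So we may push $\partial\Omega$ to the right and $\partial B$ to the left near $w$, and push the rest of $\partial\Omega$ slightly inwards. This gives contours $\Gamma_+$ around $a_1$ and $\Gamma_-$ around $-a_2$. They leave $w$ along $\arg\zeta=\pm\pi/3$ and $\arg\zeta=\pm2\pi/3$ respectively, and
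\begin{equation}\label{strict}
\pm(U-U(w))<0,\qquad\pm\log|\lambda/\lambda(w)|>0\qquad\text{on }\Gamma_\pm\setminus\{w\}.
\end{equation}

\subsection{Convergence of the gap probabilities}

\begin{proof}[Proof of Theorem \ref{airy}]
Fix $\tau_1<\dots<\tau_N$ and $s_1,\dots,s_N$, and put $\varepsilon=(\kappa n)^{-1/3}$. Label the edge from $x^{r,k-1}$ to $x^{r,k}$ by its endpoint $x=x^{r,k}$. For $r=r(\tau_j)$ define the coordinate $s$ of this edge by
$$k=n\ell(\rho)+\ell'(\rho)(r-\rho n)-s/\varepsilon .$$
By the last identity in \eqref{taylor}, $\varepsilon(n\ell(r/n)-k)=s+\tau_j^2+o(1)$. So we must show that the probability that the grove contains all edges with $s\geq s_j$ in the row $r(\tau_j)$, for every $j$, tends to $\det(1-\mathcal K)$. This probability is the Pfaffian \eqref{pf}. We absorb the factors $c_e$ into the rows and columns with $\alpha=1$.

\smallskip
{\it Step 1: the $g$-terms.} For $z$ of level $0$, formula \eqref{greenres} with $b_0=\mp a_3$ gives
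$$g_i(z)=\frac1{2i}\Res_{u=a_1}\frac{E_z}u\quad(z_3\geq0),\qquad g_i(z)=-\frac1{2i}\Res_{u=-a_2}\frac{E_z}u\quad(z_3<0).$$
In the second case $g_i(z)=0$ unless $z_2<0$, and then $\log|E_z|=|z_2|(U_1-U_2)+|z_3|(U_1-U_3)$. Take the boundary of the sector $(30^\circ,90^\circ)$, truncated near $0$ and $\infty$. On it, both $U_1-U_2$ and $U_1-U_3$ are strictly smaller than at $w$. Hence
\begin{equation}\label{reverse}
|g_i(z)|\leq C|E_z(w)|\,e^{-c|z_3|}\qquad(z_3<0).
\end{equation}

\smallskip
{\it Step 2: a triangular change of basis.} Apart from the terms \eqref{reverse}, the index $(x,1)$ enters the matrix only through a residue at $a_1$ containing the form
$$\omega_x=\frac1{\sqrt3}\,E_x\Big(1-\frac1\lambda\Big)\frac{du}u .$$
The function
$$Q=2i\sqrt3\,\frac{u\lambda'}{(\lambda-1)^2}=-\Big(u+\frac1u\Big)$$
is holomorphic on $\overline\Omega$ and equals $1$ at $a_1$. So $Q=\sum_{l\geq0}Q_l\lambda^{-l}$, with $Q_0=1$ and $|Q_l|\leq C\lambda(w)^l$.

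Replace the row and the column $(x^{r,k},1)$ by the sum over $0\leq l<k$ of $Q_l$ times the row or column $(x^{r,k-l},1)$. This preserves the Pfaffian. The terms with $l\geq k$ would be regular at $a_1$ and would not affect the residues. So the effect is to replace $\omega_x$ by $Q\omega_x=2i\,E_x\,d\log\lambda/(\lambda-1)$.

Next divide the row and column $(x,1)$ by $E_x(w)$, and multiply the row and column $(x,2)$ by $E_x(w)$. Write $\hat E_x=E_x/E_x(w)$. After the change $v\to-v$, the entry in position $(x,1),(y,2)$ is
\begin{equation}\label{entry}
P(x,y)+\frac1{(2\pi i)^2}\oint_{\Gamma_+}\oint_{\Gamma_-}\frac{\hat E_x(u)}{\hat E_y(v)}\,\frac{\lambda(v)-1}{\lambda(u)-1}\,\frac{\lambda'(u)}{\lambda(u)}\,\frac{u+v}{2v}\,\frac{dv\,du}{u-v},
\end{equation}
where we separate the contours by cutting off their tips along $\Re\zeta=\pm\varepsilon$. If $x_3\geq y_3$, then
\begin{equation}\label{heat}
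P(x,y)=-\Res_{u=a_1}\hat E_{x-y}\,d\log\lambda=\frac1{2\pi i}\int_{-i\pi}^{i\pi}\hat E_{x-y}\,d\zeta ,
\end{equation}
which equals $\delta_{xy}$ when $x_3=y_3$. If $x_3<y_3$, then $P(x,y)=O(ne^{-cn^{2/3}})$, by \eqref{reverse} and the bound on $Q_l$.

\smallskip
{\it Step 3: limits of the entries.} Let $x,y$ have coordinates $(\tau,s)$ and $(\tau',s')$. By \eqref{taylor}, near $w$
$$\log\hat E_x=\tfrac13(\zeta/\varepsilon)^3+(\tau+o(1))(\zeta/\varepsilon)^2-s\zeta/\varepsilon+O(n\zeta^4+n^{2/3}\zeta^3).$$
Away from $w$, the factor $e^{-cn}$ provided by \eqref{strict} dominates the factor $e^{O(n^{2/3})}$ due to $r-\rho n$. Moreover $\pm\log|\lambda/\lambda(w)|\geq\varepsilon$ on $\Gamma_\pm$. Hence, uniformly for $s$ bounded below,
$$\int_{\Gamma_\pm}|\hat E_x|^{\pm1}\,|du|\leq C\varepsilon e^{-s}.$$

The $11$ and $22$ entries are integrals over $\Gamma_+\times\Gamma_+$ and $\Gamma_-\times\Gamma_-$ in which all other factors are bounded. So they are $O(\varepsilon^2e^{-s-s'})$.

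The double integral in \eqref{entry} is $O(\varepsilon e^{-s-s'})$. Divided by $\varepsilon$, it converges locally uniformly to minus the second term of \eqref{airykernel}. The sign arises because $\Gamma_+$ is traversed downwards in the $\zeta$-plane.

For $\tau>\tau'$, apply Laplace's method to \eqref{heat}, using Lemma \ref{monotone} and \eqref{taylor}. It shows that $P/\varepsilon$ converges to minus the first term of \eqref{airykernel}. The proof of Lemma \ref{monotone} for $|\mu|$ also applies to the lines $\Re\zeta=\pm\varepsilon$. Shifting the contour to one of them gives $|P|\leq C\varepsilon e^{-|s-s'|}$.

\smallskip
{\it Step 4: summation.} Write the matrix as $J+M'$, where $J$ comes from the terms $\delta_{xy}$. Then $\Pf(J+M')=\sum_I\Pf M'_I$, summed over subsets $I$ of our edges.

For edges in the row $r(\tau_j)$, multiply the rows and columns with $\alpha=1$ by $e^{-2\delta js}$, and those with $\alpha=2$ by $e^{2\delta js}$. This preserves each $\Pf M'_I$. Recall that $s=O(n^{2/3})$. For a small fixed $\delta>0$, Steps 2 and 3 show that every entry of $M'$ is now at most $C\varepsilon e^{-\delta(s+s')}$. By Hadamard's inequality,
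$$|\Pf M'_I|\leq(2|I|)^{|I|/2}\prod_{x\in I}C\varepsilon e^{-2\delta s}.$$
So we may pass to the limit term by term. The $11$ and $22$ entries do not contribute, and the series converges to the Fredholm expansion of $\det(1-\mathcal K)$.
\end{proof}

\section{Discussion and conclusion}

We have described groves by a pair of free fermions, subject on each wall to the vanishing of one of three linear forms that add up to zero. These forms correspond to the residues at the three poles of the discrete exponential. This gave the kernel \eqref{main} on every stepped surface, and from it the local statistics, the limit shape and the edge fluctuations of uniform groves.

The kernels $K_w$ are transfer currents of the kind used in \cite{K19} to define determinantal spanning forests. One turn around the center of the triangle changes $w$ into $-w$, and so transposes $K_w$. This monodromy reflects the lack of a coherent orientation of the trees, and accounts for a Pfaffian process having determinantal local limits.

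Two natural questions are not settled here. The first concerns the fluctuations of the heights. We expect the odd part of a Gaussian free field on the $w$-disc, a double cover of the arctic disc. A proof along the lines of Section 5 would need a much better bound on the weight of long cycles. The second concerns the center, where \eqref{deriv} has a double zero. It suggests that the meeting point of the three families of trees fluctuates on the scale $n^{2/3}$, and its limiting law is unknown to us.

\end{document}
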